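\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,paralist}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newenvironment{enumb}{\begin{compactenum}[(a)]}{\end{compactenum}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Non-uniruled moduli spaces of pointed curves]{Non-uniruled moduli spaces of pointed curves in every characteristic}
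\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space $M_{g,n}$ of $n$-pointed curves of genus $g\geq2$ is not uniruled in characteristic $p$, not even inseparably, if $n\geq 2pg^3$ and either $p\geq13$ or $g\geq10^9$. The second case includes the characteristics $2,3,5,7$, in which the cohomological obstruction vanishes in genus one. In particular, there are only finitely many pairs $(g,p)$ with $g\geq1$ such that $M_{g,n}$ is uniruled for infinitely many $n$.
\end{abstract}
\maketitle

\section{Introduction}

A question going back to Severi asks for which $g$ and $n$ the general curve of genus $g$ with $n$ marked points can be written down with free parameters, that is, when the moduli space $M_{g,n}$ is unirational. It is convenient to study a weaker property. A variety $Y$ is \emph{uniruled} if there is a dominant rational map $\mathbb P^1\times B\dashrightarrow Y$ with $\dim B=\dim Y-1$. We allow this map to be inseparable.

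In characteristic $0$, one disproves uniruledness by constructing a pluricanonical form. This fails in characteristic $p$, where varieties of general type can be unirational \cite{Sh}.

We work over $k=\overline\F_p$. By specialisation, the results hold over every algebraically closed field of characteristic $p$. We prove the following (see Theorems \ref{thm:13} and \ref{thm:large}).

\begin{thm}\label{thm:main}
Let $g\geq2$ and $n\geq 2pg^3$. Then $M_{g,n}$ is not uniruled in characteristic $p$ in each of the following cases:
\begin{enumerate}
\item $p\geq13$ and $g$ is arbitrary;
\item $g\geq10^9$ and $p$ is arbitrary.
\end{enumerate}
\end{thm}

Together with Sawin's theorem in genus one, this shows that for all but finitely many pairs $(g,p)$ with $g\geq1$, only finitely many of the spaces $M_{g,n}$ are uniruled. We have not optimised the constants. We do not decide the pairs with $p\leq11$ and $2\leq g<10^9$, and the method gives nothing for $n=0$.

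\subsection{History}
Over $\mathbb C$, the space $M_g$ is of general type for $g\geq24$ by work of Harris, Mumford and Eisenbud \cite{HM,EH}. Logan \cite{Lo} proved the same for $M_{g,n}$ with $g\geq4$ and $n$ large.

In characteristic $p$, Ekedahl \cite{Ek} and Esnault \cite{Es} found obstructions to unirationality in the $p$-adic valuations of Frobenius eigenvalues. Sawin \cite{Sa} extended them to uniruledness. Using ordinary cusp forms, he proved that $M_{1,n}$ is not uniruled for $n\geq p\geq11$, and he observed that there are no such forms for $p\leq7$. He also raised the problem in large genus, for $n=0$, and pointed to the non-tautological cohomology as the difficulty. Our proof produces the required eigenvalues without determining this cohomology.

Several ingredients have older models. Lemma \ref{lem:van} is an $\ell$-adic counterpart of Baudin's Grauert--Riemenschneider theorem \cite{Ba}. Proposition \ref{pro:hida} follows Hida's principle \cite{Hi} that the number of unit roots depends $p$-adically continuously on the weight. Hasse--Witt matrices near products of supersingular elliptic curves were studied by Koblitz \cite{Ko}, and our expansions of them imitate the plumbing formulas for period matrices \cite{Fa}.

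\subsection{Structure of the paper}
The Artin--Schreier--Witt classes of an ordinary curve define a finite \'etale cover of the ordinary locus in $\overline\cM_g$, the Igusa cover. We construct a unit root class on it by prescribing a residue at infinity.

Chapter 2 contains the facts on unit roots and residues that we need. In Chapter 3, we show that a single non-zero class on the Igusa cover implies the theorem. In Chapter 4, we describe this cover near curves with supersingular elliptic components by a Deligne--Lusztig variety, and we derive a criterion for the existence of a class.

In Chapter 5, we apply the criterion to chains of elliptic curves. It contains an ampleness condition, which here requires $p\geq13$. In Chapter 6, we meet this condition for every $p$ by gluing supersingular elliptic curves along a nearly complete graph. The main difficulty is that a supersingular curve has no unit roots to account for the positions of the nodes. We overcome it with double edges, which make the Hasse--Witt matrix depend on these positions.

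\section{Preliminaries}

\subsection{Unit roots}
Fix a prime $\ell\neq p$ and an isomorphism $\Lambda:=\overline\Q_\ell\cong\overline\Q_p$. Stacks are separated Deligne--Mumford stacks of finite type. Their cohomology can be computed on the coarse space. All objects are defined over some finite field $\F_q$. Let $U^i(Y,\cF)\subseteq H^i_c(Y,\cF)$ be the sum of the generalised eigenspaces of Frobenius whose eigenvalues are $p$-adic units. We put $\chi(Y,\cF):=\sum(-1)^i\dim U^i(Y,\cF)$, and we omit $\cF$ if $\cF=\Lambda$.

A sheaf has \emph{slopes $\geq c$} if $\alpha/q^c$ is an algebraic integer for every Frobenius eigenvalue $\alpha$ at every $\F_q$-point, for all $q$. For slopes $\geq0$, the eigenvalues on $H^i_c$ are algebraic integers, and they are divisible by $q^{i-\dim Y}$ if $i>\dim Y$ \cite[5.2.2]{De}. Hence $U^i(Y,\cF)=0$ for $i>\dim Y$. By twisting, we also get
\begin{equation}\label{eq:slope}
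U^*(Y,\cF)=0\quad\text{if $\cF$ has slopes $\geq c>0$.}
\end{equation}
For slopes $\geq0$ we can reduce the $L$-function modulo the maximal ideal of $\overline\Z_p$. By the trace formula, the degree of the resulting rational function is
\begin{equation}\label{eq:deg}
\deg\overline L(Y,\cF)=-\chi(Y,\cF).
\end{equation}

\begin{lem}\label{lem:van}
Let $Y$ be the coarse space of an irreducible smooth stack, and let $f\colon Y\to S$ be a proper surjection onto an affine variety of dimension $d$. Let $S^\circ\subseteq S$ be a smooth dense open set on which the sheaves $R^jf_*\Lambda$ are lisse. Then
\[
\dim U^i(Y)\leq\sum_{j\leq i-d}\dim IH_c^{i-j}(S,R^jf_*\Lambda|_{S^\circ}).
\]
In particular, $U^i(Y)=0$ for $i<d$.
\end{lem}
\begin{proof}
If $\dim Z\leq e$, then the eigenvalues on $H^*(Z)$ divide $q^e$. For smooth $Z$ this follows by duality. The general case follows by induction on $e$ from a Galois alteration \cite[7.3]{dJ} and the long exact sequence of a modification.

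By the decomposition theorem \cite{BBD}, $H^*_c(Y)$ has a Frobenius-stable filtration whose quotients are the groups $H^*_c(S,{}^{\mathrm p}\mathcal H^jRf_*\Lambda)$. Each of these perverse sheaves is the sum of its intermediate extension from $S^\circ$ and a perverse sheaf $P_j$ supported on $\iota\colon S\setminus S^\circ\to S$. Since $Rf_*\Lambda$ splits geometrically, $H^*_c(S,P_j)$ is a Frobenius subquotient of $H^*_c(S\setminus S^\circ,\iota^!Rf_*\Lambda)$. This group is dual to $H^*(f^{-1}(S\setminus S^\circ))(\dim Y)$, so its eigenvalues are divisible by $q$. Only the intermediate extensions remain, and $IH^a_c$ vanishes for $a<d$ by Artin's theorem.
\end{proof}

\begin{lem}[Sawin]\label{lem:sawin}
If $Y$ is the coarse space of an irreducible smooth proper stack of dimension $d$ and $U^d(Y)\neq0$, then $Y$ is not uniruled.
\end{lem}
\begin{proof}
For a uniruled variety, all eigenvalues on $H^d_c$ divide $q^{d-1}$ \cite[\S1]{Sa}. A unit eigenvalue $\alpha$ gives the eigenvalue $q^d/\alpha$ by Poincar\'e duality.
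\end{proof}

\subsection{Residues}
For a function field $K/k$ of transcendence degree $d$, put $H^i(K):=\varinjlim H^i(V,\Lambda(i))$, where $V$ runs over the smooth models. This vanishes for $i>d$. We have cup products, Kummer classes $(x)\in H^1(K)$, and a residue $\partial_w\colon H^i(K)\to H^{i-1}(\kappa(w))$ for every divisorial valuation $w$. We call $w$ a \emph{pole} of $\alpha$ if $\partial_w\alpha\neq0$. In a finite extension, pull-back is injective and commutes with residues up to the ramification index, and $\partial_w\circ\operatorname{tr}=\sum_{w'\mid w}\operatorname{tr}\circ\,\partial_{w'}$.

Let $\Omega(K)=\varinjlim U^d(V)^\vee$ be the unit root part of $H^d(K)$. For a dense open set $V'\subseteq V$ there is an exact sequence
\[
U^{d-1}(V\setminus V')\to U^d(V')\to U^d(V)\to0 .
\]
Thus, for a normal model $V$,
\begin{equation}\label{eq:regular}
U^d(V)^\vee=\{\alpha\in\Omega(K):\text{no prime divisor of $V$ is a pole of }\alpha\}.
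\end{equation}
If $V$ is smooth, these classes come from $H^d(V,\Lambda(d))$, so they have no pole centred on $V$.

A valuation $w$ of $K_1(x_1,\dots,x_s)$ is \emph{monomial in the $x_i$} if $w(\sum a_\nu x^\nu)=\min w(a_\nu x^\nu)$ for all $a_\nu\in K_1$.

\begin{lem}\label{lem:prod}
Let $K_1\subseteq K$ be function fields and $0\neq\alpha\in\Omega(K_1)$.
\begin{enumb}
\item For $\beta\in H^*(K)$, every pole of $\alpha\cup\beta$ restricts on $K_1$ to the trivial valuation or to a pole of $\alpha$.
\item If $K=K_1(x_1,\dots,x_s)$ with independent variables, then $\alpha\cup(x_1)\cup\dots\cup(x_s)$ is non-zero, and its poles are monomial in the $x_i$.
\item A pole of an exterior product of classes is non-trivial on at least one factor.
\end{enumb}
\end{lem}
\begin{proof}
Let $w_1$ be the restriction of $w$ to $K_1$. It is trivial or divisorial. In (a), suppose that it is divisorial and not a pole. Then $\alpha$ specialises to $\kappa(w_1)$, where it vanishes for reasons of degree. So $\partial_w(\alpha\cup\beta)=0$.

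In (b) we may assume $s=1$, by (a) and induction. The residue at $x_1=0$ is $\pm\alpha$. If $w$ is not monomial, there is a $w$-unit $y=ax_1^n$ with $a\in K_1$ and $n\geq1$ whose residue $\bar y$ is algebraic over $\kappa(w_1)$. As $\alpha\cup(a)=0$, we have $n\alpha\cup(x_1)=\alpha\cup(y)$. This class is unramified if $w_1$ is trivial. Otherwise its residue is a multiple of $\partial_{w_1}\alpha\cup(\bar y)$, which vanishes for reasons of degree.

In (c), a valuation which is trivial on all factors is centred on a product of open sets on which the class is defined.
\end{proof}

\subsection{Lifting residues}

\begin{lem}\label{lem:lift}
Let $R\subseteq K$ be a finitely generated algebra of dimension $d$, and let $V\to\Spec R$ be a model of $K$. Let $v$ be a divisorial valuation of $K$ which has no centre on $V$ and whose centre on $\Spec R$ is a divisor. Suppose that no pole of $\alpha\in\Omega(\kappa(v))$ is non-negative on the image of $R$. Then there is $\beta\in\Omega(K)$ with $\partial_v\beta=\alpha$ which has no pole centred on $V$, and no pole other than $v$ whose centre on $\Spec R$ is a divisor.
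\end{lem}
\begin{proof}
We may assume that $V$ is open in a normal variety $\overline V$ which is proper over $R$. Then $v$ corresponds to a prime divisor $D\subseteq\overline V\setminus V$. By \cite[4.1]{dJ} there is a smooth alteration $Y\to\overline V$ with a smooth prime divisor $D'$ dominating $D$. By \eqref{eq:regular}, the pull-back of $\alpha$ lies in $U^{d-1}(D')^\vee$. Lemma \ref{lem:van} gives $U^{d-1}(Y)=0$, so the residue map
\[
U^d(Y\setminus D')^\vee\to U^{d-1}(D')^\vee
\]
is surjective. Let $\beta$ be the trace of a preimage, divided by $[k(D'):k(D)]$. Then $\partial_v\beta=\alpha$, and $\beta$ has no pole centred on $\overline V\setminus D$.
\end{proof}

Let $A$ be an ample $\Q$-divisor, not necessarily effective, on a normal projective variety $B$. Choose a very ample multiple $NA$, and let $R(A)\subseteq k(B)$ be the algebra generated by $H^0(B,NA)$. A valuation $w$ is non-negative on $R(A)$ if and only if $w(A)\leq0$. The complement of the support of $A$ is an open subset of $\Spec R(A)$.

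\begin{lem}\label{lem:corner}
Let $B$ be smooth projective of dimension $d$, let $A$ be an ample $\Q$-divisor, and let $D_1,\dots,D_d$ be effective divisors. Let $Z\subseteq\bigcap D_j$ be a finite set outside the support of $A$, at whose points each $(D_1\cap\dots\cap D_j)_{\mathrm{red}}$ is smooth of codimension $j$. Let $\varepsilon>0$ be rational. Then there is $\alpha\in\Omega(k(B))$ with any prescribed iterated residues along these flags at the points of $Z$, such that every pole satisfies $w(A+\varepsilon\sum D_j)>0$.
\end{lem}
\begin{proof}
Put $R=R(A)$. Choose $f_1,\dots,f_d,h\in R$ such that $\Spec R[1/h]$ is a neighbourhood of $Z$ outside the support of $A$ on which $D_j=\dv f_j$. The valuations with $w(A+\varepsilon\sum D_j)\leq0$ are those centred on an open subset of a blow-up of $B$. On this subset the elements of $R$ are regular, and $f_1\cdots f_d$ vanishes only where $h$ does. After replacing $h$ by a power, it therefore suffices to find $\alpha$ without poles centred on $V=\Spec R[h/(f_1\cdots f_d)]$.

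We prove this for all such data $(R,f_j,h,Z)$ by induction on $d$, the case $d=0$ being trivial. On each component of $\{f_1=0\}$ meeting $Z$, the induction gives a class with the prescribed residues and with no pole that is non-negative on the image of $R_1=R[h/(f_2\cdots f_d)]$. We lift these classes by Lemma \ref{lem:lift}, applied to $V\to\Spec R_1$, and add the lifts.
\end{proof}

\section{The Igusa Cover and Marked Points}

From now on, $\cM=\overline\cM_g$ and $d=3g-3$. Let $\pi\colon\mathcal C\to\cM$ be the universal curve and $\cR=R^1\pi_*\Lambda$. Let $\Delta=\Delta_0+\Delta_+$ be the boundary, where $\Delta_+$ accounts for the separating nodes. The Hodge class $\lambda$ is semiample \cite[V.2]{FC} and big, and $12\lambda-\Delta$ is ample \cite{Co}.

The determinant of Frobenius on $R^1\pi_*\mathcal O$ defines the Hasse divisor $H$, of class $(p-1)\lambda$. Hence the coarse space of the ordinary locus $\cM^o=\cM\setminus H$ is proper and birational over an affine variety $S$. The \emph{Igusa cover} $\rho\colon\cI\to\cM^o$ is the finite \'etale cover which classifies bases of $H^1(C,\Z/p^2)$.

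\begin{lem}\label{lem:conc}\
\begin{enumb}
\item We have $U^a(\cM^o,\cR^{\otimes i})=0$ for all $a\neq d$ and $i\geq0$.
\item If $U^d(\cM,\cR^{\otimes n})\neq0$ with $n\geq1$, then $M_{g,n'}$ is not uniruled for any $n'\geq n$.
\end{enumb}
\end{lem}
\begin{proof}
Let $\mathcal Y_n$ be Hassett's smooth proper stack of stable curves with $n$ points of weight $1/n$ \cite{Ha}. It is birational to $\cM_{g,n}$. Its map to the fibre power $\mathcal C^n$ is an isomorphism over smooth curves. The fibres are products of Losev--Manin spaces, which are smooth projective toric varieties. So the higher direct images have slopes $\geq1$, and the same is true of $R^2\pi_*\Lambda$. The class $c_1(\omega_\pi)$ and the trace map split off $\Lambda$ from $R\pi_*\Lambda$. Now \eqref{eq:slope} and the K\"unneth formula give, for $\mathcal B=\cM$ or $\cM^o$,
\begin{equation}\label{eq:kunneth}
U^j(\mathcal Y_n|_{\mathcal B})\cong\bigoplus_iU^{j-i}(\mathcal B,\cR^{\otimes i})^{\binom ni}.
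\end{equation}
With Lemma \ref{lem:sawin}, this proves (b) for $n'=n$. The rest of (b) follows because the general fibre of $M_{g,n'+1}\to M_{g,n'}$ has genus $g$.

For (a) we apply Lemma \ref{lem:van} to $\mathcal Y_n|_{\cM^o}\to S$, with $S^\circ$ independent of $n$. On $S^\circ$, the $j$-th direct image is a sum of $O(n^j)$ local systems from a finite list which depends only on $j$. Hence $\dim U^{d+j}(\mathcal Y_n|_{\cM^o})=O(n^j)$ as $n\to\infty$. If $U^a(\cM^o,\cR^{\otimes i})\neq0$, then \eqref{eq:kunneth} yields $\binom ni=O(n^{a+i-d})$, so $a\geq d$. We already know that $a\leq d$.
\end{proof}

\begin{pro}\label{pro:hida}
If $U^d(\cI)\neq0$, then $M_{g,n}$ is not uniruled for $n\geq2pg^3$.
\end{pro}
\begin{proof}
Let $P$ be the least power of $p$ with $\varphi(P)>g$, so $P\leq2pg$. If $\gamma\in\GL_g(\Z_p)$ has finite order, then $\gamma^{P/p}$ has order prime to $p$. Therefore the eigenvalues $x=(x_1,\dots,x_g)$ of $\gamma$ satisfy
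\[
e_i(x^P)=e_i(x^{P/p})\qquad(1\leq i\leq g),
\]
where the $e_i$ are the elementary symmetric polynomials. The leading forms $e_i(x^P)$ are a regular sequence in $\Q[e_1,\dots,e_g]$. So the quotient by these relations is spanned by polynomials of degree at most $\sum_i i(P-1)$ in $x$. Take the idempotent of the point $(1,\dots,1)$, multiply by $e_g$ and clear denominators. We obtain $\Theta\in e_g\Z[e_1,\dots,e_g]$ of degree at most $Pg(g+1)/2\leq2pg^3$, with $\Theta(1)\neq0$, which vanishes on all other elements of finite order.

Substituting $\bigwedge^i\cR$ for $e_i$, we form the virtual sheaf
\[
\mathcal G=|\GL_g(\Z/p^2)|\cdot\Theta(\cR)-\Theta(1)\cdot\rho_*\Lambda
\]
on $\cM^o$. The corresponding virtual character $\Psi$ of $\GL_g(\Z_p)$ vanishes on all elements of finite order, since the kernel of reduction modulo $p^2$ is torsion-free.

We claim that all Euler factors of $\mathcal G$ on the coarse space reduce to $1$. A closed point with residue field $\F_q$ comes from a curve $C/\F_q$. Let $F$ be its Frobenius. The trace of $F^n$ on the stalk is the average of $\operatorname{tr}(aF^n\mid\mathcal G_C)$ over $a\in\Aut(C_k)$. Here $aF^n$ is the Frobenius of a twist of $C$ over $\F_{q^n}$. Its unit eigenvalues are its eigenvalues on $H^1(C_k,\Z_p)$, and the others tend to $0$ as $n\to\infty$. In $\GL_g(\Z_p)$, the powers $F^{p^{\nu!}}$ converge to an element $F_0$ of finite order which normalises the image of $\Aut(C_k)$. For $n=jp^{\nu!}$ and $\nu\to\infty$, the trace therefore tends to the average of the numbers $\Psi(aF_0^j)=0$. It also tends to the $j$-th power sum of the Teichm\"uller lifts of the reduced eigenvalues. As $j\geq1$ is arbitrary, the claim follows.

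By \eqref{eq:deg} we get $\chi(\cM^o,\mathcal G)=0$. By Lemma \ref{lem:van} and the hypothesis, $\chi(\cI)\neq0$. So some monomial of $\Theta$ gives a sheaf $\cF=\bigwedge^g\cR\otimes\cdots$ with $\chi(\cM^o,\cF)\neq0$. It is a summand of $\cR^{\otimes n}$ with $g\leq n\leq2pg^3$, and $U^d(\cM^o,\cF)\neq0$ by Lemma \ref{lem:conc}(a). On $H$, the sheaf $\bigwedge^g\cR$ has slopes $\geq1/(2g)$. Hence $U^d(\cM,\cF)\neq0$ by \eqref{eq:slope}, and Lemma \ref{lem:conc}(b) applies.
\end{proof}

\section{Degenerations and Hasse--Witt Matrices}

\subsection{The local model}
Let $m=2\mu$ be even, and equip $k^m$ with the form $x^Ty$. For a complete flag $W$, define the flag $W'$ by $W'_b=(W_{m-b}^{(p)})^\perp$. The flags with $W=W'$ are the chambers of the building of the finite unitary group. The flags $W$ opposite to $W'$ form a Deligne--Lusztig variety $X$ of dimension $\binom m2$.

Let $\overline X$ be the variety of arrays of subspaces $V_{a,b}$ of dimension $a+b-m\geq0$, for $a,b\leq m$, with
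\[
V_{a,b}\subseteq V_{a+1,b}\cap V_{a,b+1},\qquad V_{a,m}=W_a,\qquad V_{m,b}=W'_b .
\]
This is the compactification of \cite[9.10, 9.11]{DL} for a reduced word of the longest permutation. It is smooth and projective. Its boundary has normal crossings and consists of the $\binom m2$ smooth divisors $V_{a+1,b}=V_{a,b+1}$.

The intersection of all these divisors is the set of chambers. The intersection of all but one is given by $W_j=W'_j$ for all $j$ except one index $i$. As $m$ is even, $W_i$ can then vary freely between $W_{i-1}$ and $W_{i+1}$. So this intersection is a disjoint union of projective lines, and the chambers on each line are those of one panel.

A \emph{cycle} is a non-zero function $\fc$ on the chambers whose sum over every panel is zero. We call it \emph{good} if, for every chamber in its support, $W_1$ is spanned by a vector with all coordinates non-zero.

\begin{lem}\label{lem:cycle}\
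\begin{enumb}
\item Good cycles exist for all $p$ and all even $m$.
\item A cycle $\fc$ determines a non-zero class $\alpha_\fc\in\Omega(k(X))$, equivariantly for the unitary group. The centre of every pole of $\alpha_\fc$ lies in $\overline X\setminus X$ and contains a point of the support of $\fc$.
\end{enumb}
\end{lem}
\begin{proof}
(a) Choose $c\neq c'$ with $c^{p+1}=c'^{p+1}=-1$. Placing $(1,c)$ and $(1,c')$ in each of the $\mu$ pairs of coordinates gives, up to scalars, dual bases of two maximal isotropic subspaces of $\F_{p^2}^m$. Let $J$ be the $\mu\times\mu$ matrix of ones and $x\in\F_{p^2}\setminus\F_p$. Neither $1+xJ$ nor its inverse $1-\frac{x}{1+\mu x}J$ has a zero entry. Change the first basis by $1+xJ$ and the second one dually. Now all basis vectors have all coordinates non-zero, and the fundamental cycle of their apartment is good.

(b) Put $n=\dim X$. By the weight spectral sequence, the residues at the chambers identify the part of $H^n(X,\Lambda(n))$ on which the eigenvalues are roots of unity with the functions whose panel sums vanish. This defines $\alpha_\fc$.

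A non-zero class with such eigenvalues on a field of positive transcendence degree has a pole, by \eqref{eq:regular} and purity on a smooth projective alteration. So every pole $w$ of $\alpha_\fc$ can be refined to a valuation of rank $n$ with non-zero iterated residue. Its centre is a closed point in the centre of $w$, and $\alpha_\fc$ does not vanish over any \'etale neighbourhood of this point. Since the boundary has normal crossings, the point is a chamber with non-zero residue.
\end{proof}

Let $y_j$ be a local generator of the line $V_{j,m+1-j}$. The determinant $\det(y_1,\dots,y_m)$ vanishes exactly on the boundary. Indeed, $V_{a+1,b}=V_{a,b+1}$ forces $a+b+2-m$ of these lines into a space of dimension $a+b+1-m$. With variables $u_j$, put
\begin{equation}\label{eq:model}
\Phi^0=\sum_{j=1}^mu_j\,y_jy_j^T,\qquad\text{so that}\quad\det\Phi^0=u_1\cdots u_m\det(y_1,\dots,y_m)^2 .
\end{equation}
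Since $y_j\in W_j$ is orthogonal to $W_{j-1}^{(p)}$, the flag $W$ is stable under $x\mapsto\Phi^0x^{(p)}$. Over the invertible symmetric matrices, the stable flags form a finite \'etale cover. The map $(W,u)\mapsto(\Phi^0,W)$ is an immersion. By comparing dimensions, $L:=k(X)(u_1,\dots,u_m)$ is the function field of a component of this cover. This component is stable under the unitary group.

\begin{lem}\label{lem:entries}
Let $\fc$ be good. Let $w$ be a valuation of $L$ which is trivial or a pole of $\alpha_\fc$ on $k(X)$, and monomial in the $u_j$. Choose the generators $y_j$ at its centre, and assume $\min w(u_j)=0$. Then all entries of $\Phi^0$ are $w$-units, and $w(\det\Phi^0)>0$ unless $w$ is trivial.
\end{lem}
\begin{proof}
At a chamber, every $y_j$ spans $W_1$. So all coordinates of all $y_j$ are $w$-units by Lemma \ref{lem:cycle}(b). Both claims now follow from \eqref{eq:model}.
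\end{proof}

\subsection{The Hasse--Witt matrix}\label{sec:plumb}
Let $\cN\to\cM$ be the \'etale stack classifying tuples $\xi$ of $g-m$ independent classes in $H^1(C,\F_p)$. Frobenius acts on the rank $m$ bundle $\cQ=H^1(C,\mathcal O)/\langle\xi\rangle$. In a local basis it has the form $x\mapsto\Phi x^{(p)}$, and $\det\Phi$ is an equation of $H$. Over the ordinary locus, the Frobenius-stable flags in $\cQ$ form a finite \'etale cover $\cI'$ which is dominated by $\cI$.

Let $E$ be a supersingular elliptic curve, given by a Weierstrass equation with $a_1=0$. Let $\omega$ be the invariant differential and $\wp$ the $x$-coordinate. In the standard parameter $z$ we have $\omega=(1+O(z^2))dz$ and $\wp\omega=(z^{-2}+O(1))dz$. The Cartier operator kills $\omega$ and maps $H^1_{\mathrm{dR}}$ onto the regular differentials. So it sends $\wp\omega$ to $c_E\,\omega^{(p)}$ with $c_E\neq0$. It follows that $\Aut E$ acts on $\omega$ by $(p+1)$-th roots of unity.

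To compute $\Phi$, we deform a stable curve over an Artin ring by keeping its components constant and replacing the nodes by $xy=t$. A section of the dualising sheaf without residues is then a collection of meromorphic forms on the components, regular away from the nodes, subject to the following rule on both sides of each node:
\begin{equation}\label{eq:glue}
\begin{gathered}
\text{if the regular part on one branch is }\textstyle\sum_{n\geq1}a_nx^{n-1}dx,\\
\text{then the polar part on the other is }\textstyle-\sum_{n\geq1}a_nt^ny^{-n-1}dy .
\end{gathered}
\end{equation}
The relative Cartier operator is dual to Frobenius and acts componentwise. Suppose that $m$ components are copies of $E$, and that lifts $\eta_1,\dots,\eta_m$ of their differentials span a Cartier-stable module. The operator is nilpotent on this module, which is therefore orthogonal to $\xi$. Thus the $\eta_i$ are a basis of $\cQ^\vee$, and their Cartier matrix is $\Phi^T$.

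\subsection{A criterion}

\begin{dfn}
A \emph{degeneration} consists of the following data.
\begin{enumb}
\item A function field $K_0$ and a point $(C_0,\xi)\in\cN(K_0)$ such that $m$ components of $C_0$ are copies of $E$. We require that $\Spec K_0$ is a torsor under a finite group $\Gamma$ over the residual gerbe of its image. Then $\Gamma$ acts on the completed \'etale local ring $O=K_0[[z_1,\dots,z_N]]$, and $O^\Gamma$ is the completed local ring of the coarse space. We write $\fm$ for the maximal ideal of $O$.
\item A $\Gamma$-invariant monomial valuation $v$ of $O$ whose weights $v(z_i)$ are positive divisors of an integer $r$.
\end{enumb}
Write $\Phi$ in a basis lifting the one dual to the differentials $\omega$. We require:
\begin{compactenum}[(D1)]
\item All entries of $\Phi$ have value $r$, and their initial forms give a symmetric matrix $\Phi^0$.
\item The entries $\Phi^0_{ij}$ with $i\leq j$, together with certain variables $s_1,\dots,s_b$ among the $z_i$, freely generate $K_0(z_1,\dots,z_N)$ over $K_0$.
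\item Each $s_i$ divides an entry of $\Phi^0$ which is a monomial with coefficient in $K_0^\times$.
\end{compactenum}
\end{dfn}

Identify $\Phi^0$ with the matrix \eqref{eq:model}. Let $F=K_0(X)(u_1,\dots,u_m,s_1,\dots,s_b)$, where $u_j$ has weight $r$. Its subfield of weight zero is $F_0=K_0(X)(x_1,\dots,x_{m+b-1})$, where the $x_i$ are a basis of the monomials of weight zero in the $u_j$ and $s_i$. The group $\Gamma$ acts on $\cQ\otimes K_0$ by constant unitary monomial matrices, and hence it acts on $F$ and $F_0$.

Given $\alpha_0\in\Omega(K_0)$ and a good cycle $\fc$, we put
\[
\alpha=\alpha_0\cup\alpha_\fc\cup(x_1)\cup\dots\cup(x_{m+b-1})\in\Omega(F_0).
\]
By Lemma \ref{lem:prod}, every pole $w$ of $\alpha$ extends to a valuation of $F$ which is monomial in the $u_j,s_i$ and satisfies the assumptions of Lemma \ref{lem:entries}. We always use this extension, so $w(\Phi^0_{ij})=0$. For a divisor $\Delta'$ on $\cM$, take a local equation at the centre of the composite valuation $(v,w)$. We write $w(\Delta')$ for the $w$-value of its initial form.

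\begin{pro}\label{pro:crit}
Let $\Delta'$ be an effective $\Q$-divisor supported on $\Delta$, and let $a=v(\Delta')/v(H)$. Suppose that
\begin{enumb}
\item $aH-\Delta'$ is ample;
\item $\sum_{\gamma\in\Gamma}\gamma\alpha\neq0$;
\item for every pole $w$ of $\alpha$, the stable reduction of $C_0$ at $w|_{K_0}$ has $p$-rank $g-m$, and $w(\Delta')\leq0$, with strict inequality if $w|_{K_0}$ is non-trivial.
\end{enumb}
Then $M_{g,n}$ is not uniruled for $n\geq2pg^3$.
\end{pro}
\begin{proof}
The matrix $\Phi/\Phi_{11}$ is invertible over the valuation ring of $v$. So the flag cover is unramified at $v$, and \eqref{eq:model} defines a $\Gamma$-invariant extension of $v$ with residue field $F_0$. Restrict this extension to the function field $K$ of the corresponding component $V$ of the coarse space of $\cI'$, and call it $v$ again. The field $K$ is dense in the $\Gamma$-invariants of the extension of $\operatorname{Frac}O$. Hence $F_0^\Gamma$ is purely inseparable over $\kappa(v)$. By (b), the trace $\alpha'\in\Omega(\kappa(v))$ of $\alpha$ is non-zero.

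Let $\overline\cN$ be the normalisation of $\cM$ in the relevant component of $\cN$. Let $\cJ$ be the largest ideal sheaf on it with $\cJ O=\{f:v(f)\geq r\}$. On $\cN$ it contains the entries of $\Phi$. Let $\mathcal E$ be the Cartier divisor defined by $\cJ$ on its normalised blow-up. Since the weights divide $r$, the centre of $v$ on this blow-up is a prime divisor $D$. For small $\varepsilon>0$, the divisor
\[
A=(a+\varepsilon/m)H-\Delta'-\varepsilon\mathcal E
\]
is ample on the coarse space, and $v(A)=0$ because $v(H)=mr$. The positive part of $A$ lies over $H$. So $V$ maps to $\Spec R(A)$, and the centre of $v$ on $\Spec R(A)$ is a divisor.

We show that $w(A|_D)>0$ for every pole $w$ of $\alpha$. By (c), the centre of $(v,w)$ lies in $\cN$, and the differentials $\omega$ remain a basis of $\cQ^\vee$ there. Therefore
\[
w(A|_D)=(a+\varepsilon/m)\,w(\det\Phi^0)-w(\Delta')-\varepsilon\,w(\cJ),
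\]
where $w(\cJ)$ is the least $w$-value of an initial form of weight $r$ of a section of $\cJ$ at that centre. We have $w(\cJ)\leq w(\Phi^0_{11})=0$, so all three terms are non-negative. The first is positive if $w$ is non-trivial on $L$, and the second is positive if $w$ is non-trivial on $K_0$. In the remaining case, Lemma \ref{lem:prod} shows that $w(s_i)\neq0$ for some $i$. By (D3), some variable $z$ has $w(z)<0$. Since $z^{r/v(z)}\in\cJ O$, the third term is positive.

Thus no pole of $\alpha'$ is non-negative on the image of $R(A)$. By Lemma \ref{lem:lift}, $\alpha'$ is the residue of a class without poles on $V$. Now \eqref{eq:regular} gives $U^d(\cI')\neq0$. Hence $U^d(\cI)\neq0$, and Proposition \ref{pro:hida} applies.
\end{proof}

\section{Chains of Elliptic Curves}

\begin{thm}\label{thm:13}
For $p\geq13$, $g\geq2$ and $n\geq2pg^3$, the space $M_{g,n}$ is not uniruled.
\end{thm}

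We need two lemmas. In characteristic $0$, the first one holds with $10$ in place of $11$ \cite[Cor.~6.2]{GKM}.

\begin{lem}\label{lem:nef}
The class $N=11\lambda-\Delta_0-2\Delta_+$ is nef. Consequently,
\[
6\lambda-\tfrac7{13}\Delta_0-\Delta_+=\tfrac1{13}(6N+12\lambda-\Delta)
\]
is ample.
\end{lem}
\begin{proof}
First consider a family over a complete curve with smooth generic fibre of genus $h\geq2$. For $h=2$ we have $10\lambda=\Delta_0+2\Delta_+$. For $h\geq3$ we use two inequalities which are valid in all characteristics:
\[
(8h+4)\lambda\geq h\Delta,\qquad 12\lambda-\Delta\geq\sum_{i\geq1}\Bigl(\frac{4i(h-i)}h-1\Bigr)\Delta_i .
\]
The first is the slope inequality \cite{Mo}. The second follows from the non-negativity of Zhang's admissible self-intersection \cite{Zh}, by keeping only the contribution of the bridges to the local terms. They give $\frac{28}3\lambda\geq\Delta_0+\Delta_+$ and $12\lambda\geq\Delta_0+\frac83\Delta_+$. Combining these with weights $\frac25$ and $\frac35$ yields $\deg N\geq0$.

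For an arbitrary family, give a node the weight $2$ if it separates its fibre, and $1$ otherwise. After a base change, normalise along the generic nodes. Then $\deg N$ is a sum over pointed families with smooth generic fibre of terms
\[
11\lambda+\sum_iw_i\psi_i-\sum_xw_x .
\]
Here $w_i$ is the weight of the node giving the $i$-th section, and $x$ runs over the remaining nodes, with multiplicity. We show that each term is non-negative.

Let the genus be $h\geq1$. Then $\psi_i$ is the sum of a nef class pulled back from $\overline\cM_{h,1}$ and the divisors of rational tails containing $i$. A rational tail carries at least two sections, so its node is compensated. The other nodes are counted by the boundary of the unpointed family. For $h\geq2$ the first paragraph applies. For $h=1$ their number is $12\lambda$, their weight is $1$, and each of the nef classes equals $\lambda$.

Let $h=0$. Group the sections into blocks according to the connected pieces of the rest of the generic dual graph, a loop being one block. Each block has total weight at least $2$. Choose a cyclic word which contains each $i$ exactly $w_i$ times and runs twice through the blocks in the same order. On $\overline\cM_{0,n}$, the class $\psi_i+\psi_j$ is the sum of the boundary divisors separating $i$ from $j$. We sum this over all adjacent letters and divide by $2$. Every partition of the sections is crossed at least twice. A partition into unions of blocks is crossed at least four times, and only these give nodes of weight $2$.
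\end{proof}

Let $B$ be the Igusa curve of ordinary stable elliptic curves with a basis of $H^1(\,\cdot\,,\F_p)$ \cite[Ch.~12]{KM}. Let $\Sigma\to\overline B$ be the minimal smooth projective model of its universal curve.

\begin{lem}\label{lem:surface}
For $p\geq13$ there is a class $0\neq\sigma\in\Omega(k(\Sigma))$ without poles such that $[-1]^*\sigma=-\sigma$.
\end{lem}
\begin{proof}
For $p\geq17$ there are at least two supersingular $j$-invariants, so $B$ has at least two punctures. For $p=13$, the curve $\overline B$ is a cyclic cover of the $j$-line of degree $6$ with ramification indices $2,3,6$. It is thus an elliptic curve with $j=0$, which is ordinary. In both cases $U^1(B)\neq0$, so $\chi(B)<0$.

Let $\cR$ now denote the first direct image of $\Lambda$ under $\Sigma\to\overline B$. The unit root of every fibre over $B$ is congruent to $1$. So $\chi(B,\cR)=\chi(B)<0$ by \eqref{eq:deg}. The remaining fibres are supersingular or additive. Hence $U^1(\overline B,\cR)\neq0$. This is a subquotient of $U^2(\Sigma)$ on which $[-1]$ acts by $-1$.
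\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:13}]
As $p\geq13$, we can choose $E$ with $\Aut E=\{\pm1\}$. Put $m=2$, $r=g-1$ and $K_0=k(\Sigma^{g-2})$. Let $C_0$ be the chain $E_0\cup\dots\cup E_r$ with $E_0=E_r=E$. For $0<j<r$, the curve $E_j$, its two nodes $P_j,Q_j$ and the class $\xi_j$ are given by the $j$-th factor $\Sigma$. The group $\Gamma$ is generated by the involutions of the two ends and, if $g\leq3$, by the reversal of the chain. For $g\geq4$ the reversal does not preserve $\xi$.

We have $O=K_0[[h_1,h_2,t_1,\dots,t_r]]$. Here $t_j$ smooths the $j$-th node, in coordinates normalised by invariant differentials $\omega_j$. The $h_i$ are the Hasse invariants of the ends, which are parameters by Igusa's theorem \cite[12.4.3]{KM}.

On an ordinary $E_j$, the Cartier operator kills a unique form
\[
\beta_j=(\wp_j(\,\cdot-P_j)+c_j)\,\omega_j .
\]
Its value at $Q_j$ is $b_j=\wp_j(Q_j-P_j)+c_j\in K_0^\times$, which is symmetric in $P_j,Q_j$. Put $\beta_0=\omega$ and $\beta_r=\wp\omega$. Modulo $(h_1,h_2,t_1^2,\dots,t_r^2)$, the forms
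\[
(-1)^j\,t_1\cdots t_j\,b_1\cdots b_{j-1}\,\beta_j\qquad(0\leq j\leq r)
\]
satisfy \eqref{eq:glue}. The same construction works from the other end. Modulo this ideal we get
\[
\Phi\equiv\begin{pmatrix}0&\tau\\ \tau&0\end{pmatrix},\qquad\tau=(-1)^rc_E\,b_1\cdots b_{r-1}\,t_1\cdots t_r .
\]
Lift the basis to $O$, and replace the parameters $h_1,h_2$ by the diagonal entries of $\Phi$. Modulo $t_j$, the bundle $\cQ$ is a sum of two Frobenius-stable lines lifting the coordinate axes. So the off-diagonal entries lie in $\fm(h_1,h_2)+(t_j)$ for every $j$. They are therefore congruent to $\tau$ modulo $\fm(h_1,h_2,\tau)$.

Put $v(t_j)=1$ and $v(h_i)=r$. This valuation is $\Gamma$-invariant, because $\Gamma$ permutes the ideals $(t_j)$ and preserves the ideal of entries. We obtain a degeneration with $\Phi^0=\left(\begin{smallmatrix}h_1&\tau\\ \tau&h_2\end{smallmatrix}\right)$ and $s_j=t_j$ for $j<r$.

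Let $\alpha_0$ be the exterior product of $g-2$ copies of $\sigma$. The chambers are the $p+1$ points $(1:c)$ with $c^{p+1}=-1$, and every cycle is good. The orbits of $\Gamma$ have at most four elements, so we can choose $\fc$ invariant. Take $\Delta'=\frac7{13}\Delta_0+\Delta_+$. We check the conditions of Proposition \ref{pro:crit}.

(a) We have $a=\frac12$ and $\frac{p-1}2\geq6$, so Lemma \ref{lem:nef} applies.

(b) The class $\alpha$ is $\Gamma$-invariant. Indeed, the generators of $\Gamma$ fix $\alpha_0$ and $\alpha_\fc$, and they multiply the $x_i$ by elements of $K_0(X)^\times$, which does not change $\alpha$. The one exception is the reversal for $g=3$, which exchanges $t_1$ and $t_2$. It inverts $x_2=t_1^2/u_1$ up to a factor in $K_0(X)(u_1/u_2)$, and it acts on $\Sigma$ by $[-1]$. The two signs cancel.

(c) As $\alpha_0$ has no poles, every pole $w$ of $\alpha$ is trivial on $K_0$. Thus $w(\Delta')=w(\tau)=0$.
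\end{proof}

\section{Graphs of Supersingular Elliptic Curves}

In this chapter, $p$ is any prime.

\begin{thm}\label{thm:large}
For $g\geq10^9$ and $n\geq2pg^3$, the space $M_{g,n}$ is not uniruled.
\end{thm}

\subsection{The graph}
Let $m=2\mu$ be the largest even integer with $\binom m2+3m\leq g-1$. Then $m>44000$, and $b:=g-1-\binom m2$ satisfies $3m\leq b\leq6m$.

The numbers $a_j=58j+(j^2\bmod29)$ with $0\leq j<24$ have pairwise distinct differences, also modulo $\mu$. This is the Erd\H os--Tur\'an construction of Sidon sets. On the vertex set $\{0,1\}\times\Z/\mu$, join $(0,i)$ to $(1,i+a_j)$ for all $i,j$. This gives a $24$-regular bipartite graph without $4$-cycles. Pair off the edges with $j<12$ at their first endpoint, and the others at their second endpoint. This divides the edges into $6m$ paths of length two, six centred at each vertex. Choose $b$ of these paths, at least three at each centre, and call them \emph{wedges}.

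We now modify the complete graph on the $m$ vertices. For each wedge $l-i-j$, we double the edges $li$ and $ij$ and delete the edge $lj$. The resulting graph $\mathsf G$ has $\binom m2+b=g-1$ edges. Two distinct vertices are joined by at most one path consisting of two double edges.

A half-edge is \emph{special} if it belongs to a double edge, and \emph{simple} otherwise. Every vertex has at most $48$ special and more than $40000$ simple half-edges.

\subsection{The class at a vertex}
For $p=2,3,5$, let $E$ be $y^2+y=x^3$, $y^2=x^3-x$, $y^2=x^3+1$, respectively. For $p\geq7$, let $E$ be supersingular with $j\neq0$. Such a curve exists by the mass formula, since $(p-1)/24>1/6$.

Fix a vertex, with set of half-edges $I$. The positions $x_a$, $a\in I$, of the nodes vary in the abelian variety $B=E^I/E$. Let $T_{aa'}$ be the divisor $x_a=x_{a'}$. A wedge centred at the vertex has half-edges $1,2$ in one double edge and $3,4$ in the other. We attach to it the function
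\begin{equation}\label{eq:G}
G=\wp(x_1-x_3)-\wp(x_1-x_4)-\wp(x_2-x_3)+\wp(x_2-x_4).
\end{equation}
Then $\dv G=Z_G-2P_G$, where $P_G=T_{13}+T_{14}+T_{23}+T_{24}$ and $Z_G\geq T_{12}+T_{34}$. All these divisors are invariant under $\Aut E$. For a valuation $w$ of $k(B)$, put
\[
M(w)=\max_{\mathsf F}\sum_{aa'\in\mathsf F}w(T_{aa'}),
\]
where $\mathsf F$ runs over the forests with vertex set $I$.

\begin{lem}\label{lem:vertex}
There is $\alpha_B\in\Omega(k(B))$ whose translates under $\Aut E$ are linearly independent, and all of whose poles satisfy
\[
M(w)+2\sum_Gw(G)>0 .
\]
Here the sum runs over the wedges centred at the vertex.
\end{lem}
\begin{proof}
We choose distinct points $0,q_1,\dots,q_c\in E$ and place each half-edge at one of them. This will define a point $z\in B$. We start with $c$ of the wedges centred at the vertex. For the $j$-th one we specify its positions and an invariant divisor $0\leq D'_j\leq Z_G$. We also record the equation of $D'_j$ when the $q_i$ are allowed to move, with coinciding half-edges moving together. The index $j$ is taken modulo $c$.

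\emph{Case $p=2$.} Let $c=3$, let $q_1$ have order $7$, and put $q_2=2q_1$, $q_3=4q_1$. Take $(x_1,\dots,x_4)=(q_j,q_j,0,q_{j+1})$. On the divisor $D'_j=\{x_1+x_2=x_3+x_4\}$, the terms of \eqref{eq:G} are equal in pairs, so $G$ vanishes. The equations are $q_{j+1}=2q_j$.

\emph{Case $p=3,5$.} Let $\varrho$ be an automorphism of order $3$. It fixes the function $y$. Let $c=2$, let $q_1\neq0$ lie in the kernel of $1+3\varrho$, which has degree $7$, and put $q_2=(1-\varrho)q_1$. Then $(1-\varrho)q_2=q_1$. Take $(x_1,\dots,x_4)=(q_j,q_j,0,q_{j+1})$ and $D'_j=Z_G-T_{12}$. On $T_{12}$, this divisor is given by $y(x_1-x_3)=y(x_1-x_4)$. Near our point the equations are $q_{j+1}=(1-\varrho)q_j$.

\emph{Case $p\geq7$.} Write $E$ as $y^2=f(x)=x^3+a_4x+a_6$, so $a_4\neq0$. Let $c=2$, choose $q_1$ with $f'(x(q_1))=0$, and put $q_2=-q_1$. Both coordinates of $q_1$ are non-zero. Take $(x_1,\dots,x_4)=(q_j,q_j,0,0)$ and $D'_j=Z_G-T_{12}-T_{34}$. On $T_{12}\cap T_{34}$, this divisor is given by $\wp''(x_1-x_3)=0$. The equations are $f'(x(q_j))=0$.

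In all cases $(q_1,\dots,q_c)$ is an isolated solution, and each equation locally defines a translate of an abelian subvariety of codimension one. Moreover, $q_1$ has trivial stabiliser in $\Aut E$. For $p\leq5$ this holds because $\deg(\gamma-1)\leq4<7$ for every automorphism $\gamma$.

Place the other wedges centred at the vertex at $(q_1,q_1,0,0)$, and the remaining special half-edges at $0$. Assign to each simple half-edge $a$ a pair $\{a',a''\}$ of special ones, using every pair at least $25$ times. This is possible since $25\binom{48}2<40000$. Place $a$ at one of our points which differs from the positions of $a'$ and $a''$. Now $z$ is defined, and it lies outside the support of
\[
A=\frac13\sum_{a\text{ simple}}(T_{aa'}+T_{aa''})-4\sum_GP_G .
\]
A divisor $\sum n_{aa'}T_{aa'}$ is ample on $B$ if the quadratic form $\sum n_{aa'}(X_a-X_{a'})^2$ is positive definite on $\mathbb R^I/\mathbb R$. We have
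\[
(X_a-X_{a'})^2+(X_a-X_{a''})^2\geq\tfrac12(X_{a'}-X_{a''})^2
\]
and $25/6>4$. So $A$ is ample.

Choose a forest whose components are the sets of half-edges with the same position. Let $D_1,\dots,D_{\dim B}$ be the divisors $T_{aa'}$ of its edges, followed by $D'_1,\dots,D'_c$. We apply Lemma \ref{lem:corner} to the orbit of $z$ under $\Aut E$, with $\varepsilon=\frac13$, prescribing the residue $1$ at $z$ and $0$ at the other points. The orbit is free and the $D_j$ are invariant, so the translates of the resulting class are linearly independent. Finally, $A+\frac13\sum D_j$ is at most $2\sum\dv G$ plus the average of the divisors of three forests. Hence every pole satisfies
\[
M(w)+2\sum w(G)\geq w\Bigl(A+\frac13\sum D_j\Bigr)>0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:large}}
Write $B_i$, $M_i$ and $\alpha_i$ for the objects just attached to the vertex $i$. Put $K_0=k(\prod B_i)$, and glue $m$ copies of $E$ along $\mathsf G$ at the generic positions. The resulting stable curve $C_0$ has genus $g$ and $p$-rank $g-m$. Let $\xi$ be a fixed basis of $H^1(\mathsf G,\F_p)$. An automorphism of $\mathsf G$ which fixes $\xi$ preserves every circuit. Every edge is the intersection of two circuits, so the automorphism is trivial. Hence $\Gamma=(\Aut E)^m$.

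\smallskip
\emph{The matrix.} We have $O=K_0[[h_i,t_e]]$, where $h_i$ is the Hasse invariant of the $i$-th component and $t_e$ smooths the node $e$. At the nodes we use translates of the parameter $z$ of Section \ref{sec:plumb}. Modulo $(h)+(t)^3$, we look for a section $\eta_j$ whose restriction to the $i$-th component is
\[
\delta_{ij}\,\omega+\sum_ac_a\,\wp(\,\cdot-x_a)\,\omega,\qquad c_a\in(t).
\]
Since $\omega=(1+O(z^2))dz$, the coefficient $a_2$ in \eqref{eq:glue} lies in $(t)$, so only double poles occur. The rule then says that $c_a$ is $-t_e$ times the constant term at the other half of the edge $e$ containing $a$. This determines the $c_a$ recursively.

On the $i$-th component, the Cartier operator sends $\eta_j$ to $c_E(\sum_ac_a)\,\omega^{(p)}$. As $\eta_i^{(p)}$ is constant modulo $(t)^2$, the span of the $\eta_j$ is Cartier-stable. We lift the basis to $O$. Modulo $\fm(h)+(t)^3$, the entry $\Phi_{ii}$ is $h_i$ plus a quadratic form in the $t_e$, and for $i\neq j$
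\begin{equation}\label{eq:second}
\Phi_{ij}\equiv c_E\Bigl(-\sum_et_e+\sum_{(e,e')}t_et_{e'}\,\wp(x_e-x_{e'})\Bigr).
\end{equation}
The first sum runs over the edges from $i$ to $j$. The second runs over the paths of length two from $i$ to $j$, and $x_e,x_{e'}$ are the positions on the middle component.

\smallskip
\emph{The valuation.} For each double edge $\{e,e'\}$ we use the variables $s=t_e$ and $t_e+t_{e'}$. The variables $s$ get weight $1$, and all other variables get weight $r=2$. By \eqref{eq:second}, the ideal $\{v\geq2\}$ is generated by $\fm^2$ and the entries of $\Phi$. So $v$ is $\Gamma$-invariant.

The error terms above have value at least $3$, and $\Phi^0$ is symmetric. For a wedge $l-i-j$ with variables $s,s'$, and for a simple edge $e$ from $i$ to $j$, we get
\begin{equation}\label{eq:initial}
\Phi^0_{lj}=c_E\,ss'G,\qquad\Phi^0_{ij}=c_E(-t_e+\phi_e).
\end{equation}
Here $\phi_e$ is zero or a $K_0$-multiple of a product of two variables of weight $1$ from different wedges. Each remaining entry is, up to a constant and a quadratic form in the variables $s$, a variable $h_i$ or $t_e+t_{e'}$. Let $s_1,\dots,s_b$ consist of one variable of weight $1$ from each wedge. Then (D1)--(D3) hold.

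\smallskip
Let $\alpha_0$ be the exterior product of the $\alpha_i$, let $\fc$ be any good cycle, and let $\Delta'=\Delta$. We check the conditions of Proposition \ref{pro:crit}.

(a) There are $\binom m2-3b$ simple edges, with $v(t_e)=2$, and $4b$ other edges, with $v(t_e)=1$. Since $v(H)=2m$, we get
\[
a=\frac{m-1}2-\frac bm>12 .
\]
So $aH-\Delta=a(p-1)\lambda-\Delta$ is ample for every $p$.

(b) The group $\Gamma$ multiplies the initial forms $s_i$ by constants. It therefore preserves $k(X)(x_1,\dots,x_{m+b-1})$, and $\alpha$ is the exterior product of $\alpha_0$ with a non-zero class of this field. The translates of $\alpha_0$ under $\Gamma$ are linearly independent by Lemma \ref{lem:vertex}. The K\"unneth formula gives $\sum\gamma\alpha\neq0$.

(c) Let $w$ be a pole of $\alpha$. The stable reduction of $C_0$ at $w$ arises by inserting trees of rational curves where half-edges collide. Its $p$-rank is again $g-m$. Each new node cuts off a set $J$ of half-edges at one vertex. Let $n_J$ be its thickness.

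The differential $\omega$, evaluated at the section $a$, vanishes to order one along each boundary divisor of $\overline\cM_{1,|I|}$ on which $a$ lies on a rational tail. So $t_e$ is a local equation for the node $e$ multiplied by a function of value $\sum n_J$, where $J$ runs over the sets containing a half of $e$. Adding the equations of all old and new nodes, we find
\[
w(\Delta)=\sum_ew(t_e)-\sum_J(|J|-1)\,n_J .
\]
Now $w(T_{aa'})=\sum_{J\ni a,a'}n_J$, and a forest has at most $|J|-1$ edges inside $J$. Hence the second sum is at least $\sum_iM_i(w)$.

Recall that all entries of $\Phi^0$ are $w$-units. By \eqref{eq:initial}, the four edges of a wedge contribute $2w(s)+2w(s')=-2w(G)$ to the first sum. For a simple edge, $t_e$ is a Laurent polynomial in $s_1,\dots,s_b$ with constant term $-\Phi^0_{ij}/c_E$. As $w$ is monomial in these variables, $w(t_e)\leq0$. Altogether,
\[
w(\Delta)\leq-\sum_i\Bigl(M_i(w)+2\sum_{G\text{ at }i}w(G)\Bigr).
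\]
By Lemma \ref{lem:prod}, the restriction of $w$ to $k(B_i)$ is trivial or a pole of $\alpha_i$. In the first case the $i$-th bracket is zero, and in the second it is positive by Lemma \ref{lem:vertex}. If $w$ is non-trivial on $K_0$, then the second case occurs for some $i$, again by Lemma \ref{lem:prod}. This proves (c), and the theorem follows from Proposition \ref{pro:crit}. \qed

\begin{thebibliography}{GKM}
\bibitem[Ba]{Ba} J. Baudin, \emph{A Grauert--Riemenschneider vanishing theorem for Witt canonical sheaves}, arXiv:2506.14647.
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[Co]{Co} M. Cornalba, \emph{On the projectivity of the moduli spaces of curves}, J. Reine Angew. Math. 443 (1993).
\bibitem[De]{De} P. Deligne, \emph{Th\'eor\`eme d'int\'egralit\'e}, appendix to Expos\'e XXI of SGA 7 II, Lecture Notes in Math. 340, Springer, 1973.
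\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
\bibitem[DL]{DL} P. Deligne, G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).
\bibitem[EH]{EH} D. Eisenbud, J. Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\geq23$}, Invent. Math. 90 (1987).
\bibitem[Ek]{Ek} T. Ekedahl, \emph{Sur le groupe fondamental d'une vari\'et\'e unirationnelle}, C. R. Acad. Sci. Paris 297 (1983).
\bibitem[Es]{Es} H. Esnault, \emph{Varieties over a finite field with trivial Chow group of $0$-cycles have a rational point}, Invent. Math. 151 (2003).
\bibitem[Fa]{Fa} J. Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.
\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[GKM]{GKM} A. Gibney, S. Keel, I. Morrison, \emph{Towards the ample cone of $\overline M_{g,n}$}, J. Amer. Math. Soc. 15 (2002).
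\bibitem[Ha]{Ha} B. Hassett, \emph{Moduli spaces of weighted pointed stable curves}, Adv. Math. 173 (2003).
\bibitem[Hi]{Hi} H. Hida, \emph{Iwasawa modules attached to congruences of cusp forms}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).
\bibitem[HM]{HM} J. Harris, D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. 67 (1982).
\bibitem[KM]{KM} N. Katz, B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton University Press, 1985.
\bibitem[Ko]{Ko} N. Koblitz, \emph{$p$-adic variation of the zeta-function over families of varieties defined over finite fields}, Compositio Math. 31 (1975).
\bibitem[Lo]{Lo} A. Logan, \emph{The Kodaira dimension of moduli spaces of curves with marked points}, Amer. J. Math. 125 (2003).
\bibitem[Mo]{Mo} A. Moriwaki, \emph{Bogomolov conjecture over function fields for stable curves with only irreducible fibers}, Compositio Math. 105 (1997).
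\bibitem[Sa]{Sa} W. Sawin, \emph{$\overline M_{1,n}$ is usually not uniruled in characteristic $p$}, \'Epijournal G\'eom. Alg\'ebrique 3 (2019), Art. 3.
\bibitem[Sh]{Sh} T. Shioda, \emph{An example of unirational surfaces in characteristic $p$}, Math. Ann. 211 (1974).
\bibitem[Zh]{Zh} S. Zhang, \emph{Admissible pairing on a curve}, Invent. Math. 112 (1993).
\end{thebibliography}

\end{document}
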